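\documentclass[11pt]{article}
\usepackage{fullpage, times, amsmath, amssymb}

\newcommand{\cmp}{\mathop{\mathrm{cmp}}}
\newcommand{\pos}{\mathop{\mathrm{pos}}}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{result}{Result}
\newtheorem{fact}{Fact}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\rule{6pt}{6pt}$\medskip}

\title{Optimal bounded error planar range emptiness in linear space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study {\em planar range emptiness}: store $n$ points of the $n\times n$ grid so that one can quickly decide whether an axis-parallel rectangle contains any of them. Lower bounds for predecessor searching imply that $\Omega(\log\log n)$ cell probes are needed in near-linear space, even if the answers may be wrong with constant probability. In linear space, the best known query time has been $O(\log^\epsilon n)$. Every known structure with optimal query time uses superlinear space.

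We close this gap for bounded error schemes. We give a word RAM data structure of $O(n)$ words that answers a query in $O(\log\log n)$ time, with error probability $2^{-(\log\log n)^c}$ for any constant $c$. Its storage scheme tosses coins. We then consider the stricter model of Sen and Venkatesh, where the table is a deterministic function of the data and only the query scheme is randomised. There we obtain $O(n)$ words and $O((\log\log n)^2\log\log\log n)$ time. Sen and Venkatesh showed that randomised queries do not speed up predecessor searching. In the plane, they improve the best known linear space bound exponentially.

Both results rest on a comparison lemma. A point that is known only by its place in a compressed range tree can be compared with a given number, without recovering the coordinates of the point.
\end{abstract}

\section{Introduction}

\subsection{The problem and the model}
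Orthogonal range searching in the plane is the two-dimensional counterpart of predecessor searching, and one of the oldest problems in data structures. We consider its decision version. Write $[n]=\{0,\ldots,n-1\}$.

\begin{definition}[Planar range emptiness]
The data is a set $P\subseteq[n]\times[n]$ with one point in each row and each column. A query is a rectangle $[x_1,x_2]\times[y_1,y_2]$ with corners in $[n]\times[n]$. The answer says whether the rectangle contains a point of $P$.
\end{definition}
Arbitrary coordinates reduce to this case by replacing them with their ranks, at a cost of four predecessor searches per query.

In Yao's cell probe model~\cite{yao}, a storage scheme writes the data into a table, and a query scheme reads a few cells of the table adaptively. Our cells, or words, have $\Theta(\log n)$ bits, and {\em linear space} means $O(n)$ words. Randomness can enter in two ways.

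\begin{definition}[Randomised schemes]
In a {\em private coin} scheme the storage scheme is deterministic and the query scheme is randomised. In a {\em public coin} scheme the storage scheme may be randomised too. A scheme has error $\delta$ if, for every data set and every query, the answer is wrong with probability at most $\delta$.
\end{definition}
Private coin schemes are the randomised cell probe schemes of Sen and Venkatesh~\cite{sv}. Their guarantee holds even if the query is chosen by someone who has seen the table. Public coin schemes are the usual Monte Carlo data structures. Our upper bounds count all computation on a word RAM with the standard arithmetic operations, so they hold in the cell probe model as well. All time and space bounds are worst case.

\subsection{Previous work}
Randomised queries are known to help for some static problems, such as membership in the bit probe model~\cite{bmrv}. Sen and Venkatesh~\cite{sv} asked whether they help for predecessor searching. They proved that the deterministic lower bounds of Beame and Fich~\cite{bf} continue to hold. They also noted that, by a reduction of Miltersen, Nisan, Safra and Wigderson~\cite{mnsw}, such bounds carry over to planar range queries. P\u{a}tra\c{s}cu and Thorup~\cite{pt06,pt07} later determined the whole time-space tradeoff for predecessor searching, and it is the same with and without randomisation. Their bound implies that planar range emptiness needs $\Omega(\log\log n)$ probes in space $n(\log n)^{O(1)}$.

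In one dimension, linear space suffices for $O(\log\log n)$ time when the universe has polynomial size~\cite{willard}. In the plane, a long line of work has tried to achieve the same. Chazelle~\cite{chazelle} introduced compressed range trees. They use linear space, and recover the coordinates of a point in $O(\log^\epsilon n)$ time for any constant $\epsilon>0$. Alstrup, Brodal and Rauhe~\cite{abr} obtained $O(\log\log n)$ query time with $O(n\log^\epsilon n)$ words. The best bounds that we know of are those of Chan, Larsen and P\u{a}tra\c{s}cu~\cite{clp}, shown in the first two rows below.

\begin{center}
\begin{tabular}{llll}
\hline
 & Words & Query time & Scheme \\
\hline
\cite{clp} & $O(n\log\log n)$ & $O(\log\log n)$ & no error \\
\cite{clp} & $O(n)$ & $O(\log^\epsilon n)$ & no error \\
Result~\ref{res:public} & $O(n)$ & $O(\log\log n)$ & public coin \\
Result~\ref{res:private} & $O(n)$ & $O((\log\log n)^2\log\log\log n)$ & private coin \\
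\hline
\end{tabular}
\end{center}

Chan et al.\ isolate the bottleneck as the {\em ball inheritance} problem: recover a point from its place in a node of the range tree. Gr{\o}nlund and Larsen~\cite{gl} proved lower bounds for this problem in a restricted model. Closely related tradeoffs govern compressed suffix arrays; see~\cite{kk-lower,thankachan} for recent work. We know of no earlier improvement to the first two rows that comes from allowing errors. Errors have been used in one-dimensional range emptiness for another purpose, namely to use less space than the input~\cite{gglp}.

\subsection{Our results}

\subsubsection{Range emptiness}
Our main result attains linear space and optimal time together.

\begin{result}\label{res:public}
Fix $\epsilon>0$. For every $\delta\in(0,1/3]$, planar range emptiness has a public coin scheme with $O(n)$ words, error $\delta$ and query time
\[
O\bigl(\log\log n+\log^\epsilon(1/\delta)\bigr).
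\]
In particular, the bounded error cell probe complexity of the problem in linear space is $\Theta(\log\log n)$.
\end{result}
For any constant $c$, taking $\epsilon=1/c$ gives optimal time with error $2^{-(\log\log n)^c}$. So the term $\log^\epsilon n$ in the earlier bound is replaced by one that depends only on the error.

A public coin table may be wrong on some queries every time they are asked. This can be avoided at a polynomial cost in time.

\begin{result}\label{res:private}
Planar range emptiness has a private coin scheme with $O(n)$ words that, for every $\delta\in(0,1/3]$, answers queries with error $\delta$ in time
\[
O\Bigl((\log\log n)^2\,\log\frac{\log\log n}{\delta}\Bigr).
\]
The table does not depend on $\delta$.
\end{result}

\subsubsection{A comparison lemma}
Write coordinates in a base close to $\log n$. A node of the range tree then corresponds to a prefix $X$, and holds the points whose $x$-coordinate begins with $X$.

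\begin{result}\label{res:compare}
Suppose that a point $p$ is specified by a node $X$ and by the rank of $p$, in $y$-order, among the points of that node. Let $z$ be a number that begins with $X$. Within the bounds of Result~\ref{res:public}, or of Result~\ref{res:private}, one can find the first bit in which $z$ differs from the $x$-coordinate of $p$, and decide which of the two is larger.
\end{result}

\subsubsection{An application to approximate counting}
Chan and Wilkinson~\cite{cw} approximate the number of points in a rectangle, without error, with the same two tradeoffs as in~\cite{clp}. A standard sampling argument turns Result~\ref{res:public} into the following.

\begin{result}\label{res:count}
For every constant $\gamma>0$ there is a public coin scheme with $O(n)$ words that, with probability at least $2/3$, estimates the number of points in a query rectangle within a factor $1\pm\gamma$ in $O((\log\log n)^2)$ time.
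\end{result}

\paragraph{Remark:} Our schemes have two-sided error, and they do not report points. We do not improve the known bounds for ball inheritance, or for range emptiness without error. We also do not prove that errors are necessary for our bounds.

\subsection{Our techniques}
We keep the outline of the query algorithm of Chan et al.~\cite{clp}. It uses a range tree, succinct range maximum indexes, and blind searches in short lists. It needs the coordinates of a constant number of points, each known only by its place in a node. One can find a coordinate digit by digit, by following the point through the tree. To skip $2^i$ levels in one step, one stores the $2^i$ digits that are skipped. Each step length that is supported in this way costs a full copy of the input. Supporting all of them gives $O(n\log\log n)$ words, and supporting a constant number gives $O(\log^\epsilon n)$ time.

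Our first observation is that these coordinates are used only in comparisons with coordinates of the query. Such a comparison is an instance of the `greater-than' problem, which can be solved by a binary search with hashed equality tests~\cite{nisan}. The same idea underlies probabilistic z-fast tries~\cite{bbpv}. The difficulty here is to find the hash values. There is no room to store all the hash values of a point at each level of the tree. If they are spread over the levels, then reaching them requires the digits in between.

The query itself supplies these digits. When a test succeeds, the digits of the point are those of the query. We choose addresses so that, given the skipped digits, a jump of any length needs only $O(\log\log n)$ further bits. The cost of supporting jumps of length $2^i$ then falls geometrically with $i$. Constant time navigation in compact space, when the item being followed is known, also appears in recent work on inverse suffix arrays~\cite{kk-isa}.

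The private coin scheme needs a second idea. A short fixed hash value is fooled by some queries. An error correcting code would not be, but it again costs a copy of the input for each step length. Instead, we use the table as a {\em predictor}, which guesses the next digit of the point from any proposed prefix. On a false prefix the guess may be arbitrary, but it is a fixed function of the prefix. Hence few strings follow the predictor at nearly all positions, and a short checksum, chosen for the point in question, rules out all the false ones. Any other string contradicts the predictor often, and a random sample of positions exposes it.

\subsection{Organisation of the paper}
Section~\ref{sec:prelim} fixes notation and lists the known facts that we use. Section~\ref{sec:tiles} sets up the addresses. Section~\ref{sec:tests} constructs the equality tests, first with public coins and then with private coins. Section~\ref{sec:compare} proves the comparison lemma. We obtain the bounds for range emptiness in Section~\ref{sec:main}, and the bound for approximate counting in Section~\ref{sec:count}. Section~\ref{sec:conclusion} lists open problems. The appendix proves two of the known facts in the form that we need.

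\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Logarithms are to base $2$, and $n$ is larger than a suitable constant. Put
\[
L=\lceil\log(n+1)\rceil,\qquad g=\lceil\log L\rceil,\qquad \sigma=2^g,\qquad \Sigma=[\sigma].
\]
Let $D$ be the least power of two with $Dg\ge L$. Then
\[
g=\Theta(\log\log n),\qquad \sigma<2L,\qquad Dg<2L,\qquad D+1\le L,\qquad \log D\le g.
\]
We write each number in $\{0,\ldots,n\}$ as a string of $D$ digits from $\Sigma$, most significant first. The digits of a string $z$ are $z[0],z[1],\ldots$, its prefix of length $j$ is $z_{<j}$, and its restriction to an interval $W$ of positions is $z[W]$. The coordinates of a point $p$ are $x^p$ and $y^p$. For two numbers of $Dg$ bits, $\cmp(z,z')$ consists of the number of leading {\em bits} on which they agree, together with the sign of $z-z'$.

A {\em window} of {\em scale} $i$ is an interval $[j,j+2^i)\subseteq[0,D)$ with $2^i\mid j$. It {\em starts} at $j$ and {\em ends} at $j+2^i$. There are $\log D+1$ scales and $2D-1$ windows.

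Arithmetic on numbers of $O(L)$ bits takes constant time. We use a few lookup tables that depend only on $n$. They take $o(n)$ bits and are counted in the space.

\subsection{Some data structure facts}

\begin{fact}[Perfect hashing, \cite{fks}]\label{fact:fks}
Let $u=O(L)$. A set of $k$ keys of $u$ bits, each with a value of $u$ bits, can be stored deterministically in $O((k+1)u)$ bits, so that membership and lookup take constant time.
\end{fact}

\begin{fact}[Succinct indexes]\label{fact:succinct}
Consider sequences of length $n$.
\begin{enumerate}
\item[(a)] A bit sequence can be stored in $O(n)$ bits so that the number of ones in a prefix is found in constant time~\cite{jacobson,clark}.
\item[(b)] A sequence of numbers has an index of $O(n)$ bits that finds the position of the maximum, or minimum, of an interval in constant time, without access to the sequence~\cite{fh}.
\item[(c)] A sequence over $\Sigma$ can be stored in $O(ng)$ bits so that the number of entries with position in a given interval and value in a given interval is found in $O(g)$ time~\cite{chazelle,ggv}.
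\end{enumerate}
\end{fact}

\begin{fact}[Multiplicative hashing, \cite{dhkp}]\label{fact:hash}
Let $1\le k\le u$, let $a$ be a uniformly random odd number in $[2^u]$, and let $H_a(v)=\lfloor (av \bmod 2^u)/2^{u-k}\rfloor$. For distinct $v,v'\in[2^u]$, we have $\Pr[H_a(v)=H_a(v')]\le 2^{1-k}$.
\end{fact}

The next fact is the blind search of~\cite{fg,gorr}. It matters to us that the stored numbers are accessed only through $\cmp$, so we give a proof in the appendix.

\begin{fact}[Blind search]\label{fact:blind}
Let $v_1<\cdots<v_k$ be numbers of $Dg$ bits, where $1\le k\le L^3$. There is an index of $O(kg)$ bits which, given $y$, finds $|\{i:v_i<y\}|$ in constant time plus at most six calls to an oracle that maps $i$ to $\cmp(v_i,y)$.
\end{fact}

\subsection{Predecessor searching and range emptiness}
In {\em coloured predecessor searching}, each stored key is red or blue, and a query asks for the colour of its predecessor.

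\begin{fact}[\cite{pt06,pt07}]\label{fact:pt}
A public coin scheme with error $1/3$ for coloured predecessor searching on $n$ keys from a universe of size $n^{5/4}$, using $n(\log n)^{O(1)}$ cells of $O(\log n)$ bits, makes $\Omega(\log\log n)$ probes.
\end{fact}
The following consequence is well known (see~\cite{pt06,clp}). The reduction is recalled in the appendix.

\begin{fact}\label{fact:lower}
A public coin scheme with error $1/3$ for planar range emptiness, using $n(\log n)^{O(1)}$ cells of $O(\log n)$ bits, makes $\Omega(\log\log n)$ probes.
\end{fact}

\section{Tiles and handles}\label{sec:tiles}
This section is entirely deterministic. We give each point one address at each level of the range tree, in such a way that its addresses at different levels are closely related.

For strings $X,Y$ of length at most $D$, the {\em box} $(X,Y)$ is the set of pairs $(x,y)$ such that $x$ begins with $X$ and $y$ begins with $Y$. A box is {\em heavy} if it contains more than $L^3$ points of $P$, and {\em light} otherwise. A box inside a light box is light. A {\em node} of level $j$ is a string $X$ of length $j$ that is a prefix of some $x$-coordinate.

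\begin{definition}[Tiles]
An {\em $x$-tile} of level $j$ is a light box $(X,Y)$ such that $X$ is a node of level $j$, and either $Y$ is empty or removing the last digit of $Y$ gives a heavy box.
\end{definition}
A box with $|Y|=D$ contains at most one point. So for every node $X$ and every $y$ there is exactly one $x$-tile $(X,Y)$ with $Y$ a prefix of $y$. It is given by the shortest prefix that makes the box light. A tile need not contain any point.

\begin{lemma}\label{lem:count}
There are $O(n)$ heavy boxes and $O(n)$ $x$-tiles.
\end{lemma}
\begin{proof}
Each point lies in $(D+1)^2\le L^2$ boxes, so there are at most $n/L$ heavy boxes. Each tile with non-empty $Y$ is obtained by adding a digit to a heavy box, so there are at most $\sigma n/L\le 2n$ such tiles. Each remaining tile is determined by its node. The number of nodes is $\sum_{j=0}^{D}\lceil n/\sigma^{D-j}\rceil=O(n)$.
\end{proof}

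The {\em list} of level $j$ consists of all the points, sorted lexicographically by $(x^p_{<j},y^p)$. Its positions are numbered from $0$. The points of a tile are consecutive in this list. For a node $X$ of level $j$, let $\pos(X,y)$ be the number of points $p$ for which $(x^p_{<j},y^p)$ comes strictly before $(X,y)$. The {\em start} of the tile $(X,Y)$ is $\pos(X,Y0\cdots0)$.

\begin{definition}[Handles]
The {\em $x$-handle} of a point $p$ at level $j$ consists of the $x$-tile $(X,Y)$ of level $j$ that contains $p$, and the rank of $p$, in $y$-order, among the points of this tile. We write $h(p,j)=|Y|$.
\end{definition}
Thus the handle reveals $x^p_{<j}$ and the first $h(p,j)$ digits of $y^p$. Lengthening $X$ keeps a light box light, so
\begin{equation}\label{eq:mono}
D\ge h(p,0)\ge h(p,1)\ge\cdots\ge h(p,D)\ge0.
\end{equation}
We define $y$-tiles and $y$-handles by exchanging the roles of the coordinates. Everything in Sections~\ref{sec:tiles} and~\ref{sec:tests} is built for both kinds, and we describe it for the first kind only.

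\paragraph{Attaching information to points.}
We keep the heavy boxes and the tiles in dictionaries, using Fact~\ref{fact:fks}. With each tile we keep its start, its number of points, and pointers to its other data. By Lemma~\ref{lem:count}, this takes $O(n)$ words.

We will attach a constant number of {\em fields}, of $O(L)$ bits each, to every pair of a point and a level, and to every pair of a point and a window. A field for a window is kept at the level where the window starts. The fields of the points in one tile are concatenated into a block, which is preceded by an array of their offsets. A block has $L^{O(1)}$ bits, so an offset takes $O(g)$ bits. A point has $O(D)$ fields, so the offsets cost $O(Dg)=O(L)$ bits per point.

Consequently, {\em if the fields of each point have total length $O(L)$, then they take $O(n)$ words altogether, and each can be read in constant time from the handle at its level.}

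\begin{lemma}[Navigation]\label{lem:nav}
A deterministic structure of $O(n)$ words supports the following operations. The first takes $O(g)$ time and the others take constant time.
\begin{enumerate}
\item[(a)] Given a node $X$ and a number $y$, find the $x$-tile $(X,Y)$ with $Y$ a prefix of $y$.
\item[(b)] Given a position in the list of level $j$, find the $x$-handle at level $j$ of the point in that position.
\item[(c)] Given the $x$-handle of $p$ at a level $j<D$, find $x^p[j]$.
\item[(d)] {\em (Jump)} Given a window $W$, the $x$-handle of $p$ at the start of $W$, and the string $x^p[W]$, find the $x$-handle of $p$ at the end of $W$.
\item[(e)] {\em (Turn)} Given the $x$-handle of $p$ at level $j$, find the $y$-handle of $p$ at level $h(p,j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), the lengths $h$ for which $(X,y_{<h})$ is heavy form an initial segment of $\{0,\ldots,D\}$. We find its end by binary search, using the dictionary of heavy boxes.

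For (b), we mark in each list the first point of every non-empty tile, and keep an array of these tiles in order. Fact~\ref{fact:succinct}(a) identifies the tile, and subtracting its start gives the rank. This takes $O(nD)$ bits plus $O(1)$ words per tile.

For (c), we attach the digit to the pair $(p,j)$.

For (d), let $W=[j,j')$ and let $(X,Y)$ be the tile of $p$ at level $j$. Its tile at level $j'$ is $(X\,x^p[W],Y')$, and $Y'$ is a prefix of $Y$ by~(\ref{eq:mono}). We attach to $(p,W)$ the length of $Y'$ and the rank of $p$ in the new tile. These take $O(g)$ bits, whatever the length of $W$.

For (e), let $(X,Y)$ be the $x$-tile of $p$ at level $j$. The $y$-tile of $p$ at level $|Y|$ is $(X',Y)$, where $X'$ is the shortest prefix of $x^p$ that makes this box light. Since $(X,Y)$ is light, $X'$ is a prefix of $X$. We attach to $(p,j)$ the length of $X'$ and the rank of $p$ in that tile.

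Each point has received $O(D)$ fields of $O(g)$ bits, which is $O(L)$ bits in total.
\end{proof}

\section{Testing a window}\label{sec:tests}
A jump needs the digits that it skips. The query will propose these digits, and we now show how to check the proposal.

\begin{definition}[Window test]
A {\em window test} receives a window $W$, the $x$-handle of a point $p$ at the start of $W$, and a string $v\in\Sigma^{|W|}$. It has error $\eta$ if it always accepts when $v=x^p[W]$, and accepts with probability at most $\eta$ otherwise.
\end{definition}

\subsection{Public coin}
\begin{lemma}\label{lem:public}
Fix $\epsilon\in(0,1]$ and let $k\ge2g$ be an integer. With $O(n)$ additional words there is a public coin window test with error $2^{1-k}$. It takes time $t_i$ on windows of scale $i$, where $\sum_i t_i=O(g+k^\epsilon)$.
\end{lemma}
\begin{proof}
We may assume that $k\le 2Dg$, since the test below makes no errors at all for $k=2Dg$. Let $i_0$ be the least integer with $2^{i_0}g\ge k$. Then $i_0\ge1$ and $2^{i_0}\le k$.

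\paragraph{Long windows.} Choose one function $H_a$ from Fact~\ref{fact:hash}, with $u=Dg$. For every window $W$ of scale at least $i_0$, attach the $k$ bits $H_a(x^p[W])$ to $(p,W)$. The test compares them with $H_a(v)$. It takes constant time and has error $2^{1-k}$. The number of bits per point is at most
\[
\sum_{i\ge i_0}\frac{D}{2^i}\,k\;\le\;\frac{2Dk}{2^{i_0}}\;\le\;2Dg.
\]

\paragraph{Short windows.} Put $s=\lceil\epsilon i_0\rceil$. For every window $W$ whose scale is less than $i_0$ and is a multiple of $s$, attach the string $x^p[W]$ itself. There are at most $\lceil1/\epsilon\rceil$ such scales, and each costs $Dg$ bits per point.

A window of scale $i<i_0$ is a union of $2^{i\bmod s}$ consecutive windows with stored strings. We read the first string, use it to jump to the start of the second window, and continue in this way. This recovers $x^p[W]$, so the test makes no error. Summed over the scales $i<i_0$, the time is $O(\lceil1/\epsilon\rceil\,2^s)=O(k^\epsilon)$.
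\end{proof}

\subsection{Private coin}
\begin{lemma}\label{lem:private}
There is a deterministic structure of $O(n)$ additional words that supports, for every $\eta\in(0,1/2]$, a window test with error $\eta$ and time $O(g\log(1/\eta))$.
\end{lemma}
\begin{proof}
The construction has three stages. In Stage~1 we define, for each point and window, a predictor that can be evaluated in constant time on any prefix. In Stage~2 we store a checksum that rejects every false string on which the predictor is rarely wrong. In Stage~3 we reject the other false strings by sampling.

\paragraph{Stage 1: The predictor.}
Each point shares an $x$-tile with fewer than $(D+1)L^3\le L^4$ other points. By greedy colouring, we give each point a {\em name} $\nu(p)\in[L^4]$ such that the points of any one $x$-tile have distinct names. We attach $\nu(p)$ to $p$ at every level. For each tile of level $j<D$, we store a dictionary that maps the name of each of its points $q$ to the digit $x^q[j]$. By Fact~\ref{fact:fks}, these dictionaries cost $O(g)$ bits per point and level, plus $O(1)$ words per tile.

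Fix a point $p$ and a window $W=[j,j+\ell)$. We attach to $(p,W)$ the following bit string: for each $j'\in W$ in order, write $h(p,j')-h(p,j'+1)$ ones and then a zero. This is well defined by~(\ref{eq:mono}), and has length
\[
\ell+h(p,j)-h(p,j+\ell)\;\le\;2D\;=\;o(L).
\]
So one table lookup recovers $h(p,j')$ for any $j'\in W$. Over the windows of one scale, these lengths telescope to at most $2D$. Over all scales, they add up to $O(Dg)$ bits per point.

For a string $u$ of length $m<\ell$, consider the box
\begin{equation}\label{eq:box}
\bigl(\,x^p_{<j}\,u,\;\; y^p_{<h(p,j+m)}\,\bigr).
\end{equation}
If it is an $x$-tile and contains a point $q$ named $\nu(p)$, put $F(u)=x^q[j+m]$. Otherwise put $F(u)=0$. The function $F$ depends only on $P$, $p$ and $W$. Since $h(p,j+m)\le h(p,j)$, the handle of $p$ at level $j$ reveals all the digits needed to form the box~(\ref{eq:box}). Hence $F(u)$ can be computed in constant time, with two dictionary lookups.

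Let $v^*=x^p[W]$. If $u$ is a prefix of $v^*$, then~(\ref{eq:box}) is the tile of $p$ at level $j+m$, and $q=p$. Therefore
\begin{equation}\label{eq:predict}
F(v^*_{<m})=v^*[m]\qquad\mbox{for all } m<\ell.
\end{equation}

\paragraph{Stage 2: The checksum.}
Call $m$ a {\em miss} of a string $v\in\Sigma^\ell$ if $v[m]\ne F(v_{<m})$. By~(\ref{eq:predict}), $v^*$ has no misses. A string can be rebuilt from left to right from the positions of its misses and its digits at those positions. Put $r=\lfloor\ell/g\rfloor$, and let $V$ be the set of strings other than $v^*$ that have at most $r$ misses. Then
\[
|V|\;\le\;(\ell\sigma+1)^r\;=\;2^{O(rg)}\;=\;2^{O(\ell)}.
\]
View strings as integers, and let $\Delta=\prod_{v\in V}|v-v^*|$. Then $1\le\Delta\le2^{\ell g|V|}$. For $N\ge7$, the least common multiple of $1,\ldots,N$ is at least $2^N$~\cite{nair}. So some positive integer $M\le\ell g|V|+7$ does not divide $\Delta$. For this $M$,
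\begin{equation}\label{eq:check}
v\not\equiv v^*\pmod M\qquad\mbox{for all } v\in V.
\end{equation}
We attach the least such $M$, and $v^*\bmod M$, to $(p,W)$. They take $O(\ell+g)$ bits. The lengths of all the windows add up to $D(\log D+1)$, and there are fewer than $2D$ windows. So the checksums take $O(Dg)=O(L)$ bits per point.

\paragraph{Stage 3: The test.}
Given $v$, reject if $v\not\equiv v^*\pmod M$. Otherwise choose $\lceil g\ln(1/\eta)\rceil$ positions of $[\ell]$ independently and uniformly. Reject if any of them is a miss of $v$, and accept otherwise. The time is $O(g\log(1/\eta))$.

The string $v^*$ is always accepted. Suppose that $v\ne v^*$ and that $v$ passes the checksum. By~(\ref{eq:check}), $v\notin V$, so $v$ has at least $r+1>\ell/g$ misses. It is then accepted with probability at most $(1-1/g)^{g\ln(1/\eta)}\le\eta$.
\end{proof}

\paragraph{Remark:} The set $V$ has size $2^{O(D)}=n^{o(1)}$ and can be enumerated. So this table, like all the others in the paper, can be built in polynomial time.

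\section{The comparison lemma}\label{sec:compare}
In this section we assume that every window test returns the right answer. We account for errors in Section~\ref{sec:main}.

\begin{lemma}[Comparison lemma]\label{lem:compare}
Suppose that we are given the $x$-handle of $p$ at level $j$, and a number $z$ with $z_{<j}=x^p_{<j}$. Then $\cmp(x^p,z)$ can be computed with at most two window tests at each scale and $O(g)$ further time. The same holds for $y$-handles and $y^p$.
\end{lemma}
\begin{proof}
We maintain a current level $j$ and the handle of $p$ at that level, with $z_{<j}=x^p_{<j}$. To {\em try} a window $W$ that starts at $j$ means to test the string $z[W]$. If the test accepts, then we know $x^p[W]$. In that case we jump to the end of $W$ by Lemma~\ref{lem:nav}(d), and the invariant is preserved.

\paragraph{Stage 1: Growing windows.} While $j<D$, try the longest window that starts at $j$. If we reach $j=D$, then $x^p=z$. If a test rejects, go to Stage~2 with the rejected window.

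Suppose that the window tried has scale $i$. Either it is $[0,D)$, or it starts at an odd multiple of $2^i$ and hence ends at a multiple of $2^{i+1}$. So the scales tried in this stage increase strictly.

\paragraph{Stage 2: Shrinking windows.} We now have a window $W$ that starts at the current level and contains the first digit in which $x^p$ and $z$ differ. While $|W|>1$, try the left half of $W$. If the test accepts, replace $W$ by its right half, and otherwise by its left half. The scales tried in this stage decrease strictly.

At the end, $W=\{j\}$. We read $x^p[j]$ by Lemma~\ref{lem:nav}(c). The value $\cmp(x^p,z)$ is determined by $j$, $x^p[j]$ and $z[j]$.
\end{proof}

The lemma also lets us search for a $y$-coordinate within a node, although the $y$-coordinates are not stored there.

\begin{lemma}\label{lem:pos}
With $O(n)$ additional words, $\pos(X,y)$ can be computed for any node $X$ and any $y\in\{0,\ldots,n\}$ with at most six applications of Lemma~\ref{lem:compare} and $O(g)$ further time.
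\end{lemma}
\begin{proof}
For every non-empty $x$-tile, store the index of Fact~\ref{fact:blind} for the $y$-coordinates of its points. This costs $O(g)$ bits per point and level.

Find the $x$-tile $(X,Y)$ with $Y$ a prefix of $y$, using Lemma~\ref{lem:nav}(a). Then $\pos(X,y)$ is the start of the tile plus the number of its points $q$ with $y^q<y$. If the tile is non-empty, the index finds this number. It asks for $\cmp(y^q,y)$ for at most six points $q$, each specified by its rank in the tile. So we have the $x$-handle of $q$, and Lemma~\ref{lem:nav}(e) turns it into the $y$-handle of $q$ at level $|Y|$. Both $y^q$ and $y$ begin with $Y$, so Lemma~\ref{lem:compare} applies.
\end{proof}

\section{Optimal bounds for range emptiness}\label{sec:main}

\begin{theorem}\label{thm:main}
Planar range emptiness has the following word RAM schemes with $O(n)$ words and error $\delta\in(0,1/3]$.
\begin{enumerate}
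\item[(a)] For every constant $\epsilon>0$, a public coin scheme with query time $O(\log\log n+\log^\epsilon(1/\delta))$.
\item[(b)] A private coin scheme with query time $O((\log\log n)^2\log((\log\log n)/\delta))$, whose table does not depend on $\delta$.
\end{enumerate}
For $\delta=1/3$, the time in (a) is optimal among all public coin cell probe schemes with $n(\log n)^{O(1)}$ words.
\end{theorem}
\begin{proof}
Store the structures of Lemmas~\ref{lem:nav} and~\ref{lem:pos}, and those of one of the two window tests. Store also an array that gives the point in each column. For the list of each level $j$, store range maximum and range minimum indexes for the sequence of $x$-coordinates, by Fact~\ref{fact:succinct}(b). If $j<D$, store also the sequence of digits $x^p[j]$, by Fact~\ref{fact:succinct}(c). These last structures take $O(ng)$ bits per level, and $O(nDg)=O(nL)$ bits in all. So the total space is $O(n)$ words.

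\paragraph{The query.} Let the rectangle be $[x_1,x_2]\times[y_1,y_2]$. If $x_1=x_2$, the array gives the answer. Otherwise let $X$ be the longest common prefix of the digit strings $x_1$ and $x_2$, let $j=|X|$, and let $c_1<c_2$ be their next digits. The strings $X$, $Xc_1$ and $Xc_2$ are nodes. For any node $X'$, the points of $X'$ with $y$-coordinate in $[y_1,y_2]$ occupy the positions
\[
I(X')=\bigl[\pos(X',y_1),\;\pos(X',y_2+1)\bigr)
\]
of the list of level $|X'|$. We compute this interval for each of the three nodes, by Lemma~\ref{lem:pos}. The rectangle contains a point if and only if one of the following holds.
\begin{enumerate}
\item Some point $p$ in $I(X)$ has $c_1<x^p[j]<c_2$.
\item Some point $p$ in $I(Xc_1)$ has $x^p\ge x_1$.
\item Some point $p$ in $I(Xc_2)$ has $x^p\le x_2$.
\end{enumerate}
Fact~\ref{fact:succinct}(c) decides the first condition in $O(g)$ time. For the second, suppose that $I(Xc_1)$ is non-empty. We find the position of its point with the largest $x$-coordinate, and obtain the handle of this point by Lemma~\ref{lem:nav}(b). Its $x$-coordinate and $x_1$ both begin with $Xc_1$, so we can compare them by Lemma~\ref{lem:compare}. The third condition is symmetric.

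In all, we apply Lemma~\ref{lem:compare} at most $6\cdot6+2=38$ times. So there are at most $76$ window tests at each scale, and at most $76(\log D+1)\le152g$ tests altogether. The remaining work takes $O(g)$ time.

\paragraph{The error.} Call the execution in which every test returns the right answer the {\em ideal} one. It is determined by $P$ and the query, and its answer is correct. The actual execution agrees with it until one of the tests of the ideal execution errs. Each of these tests has fixed and valid arguments. By the union bound, the error of the scheme is at most $152g\eta$, where $\eta$ is the error of one test. This does not require the tests to be independent. After an error the algorithm may hold an invalid handle. We stop it, with an arbitrary answer, if it makes an invalid access or exceeds the time bound of the ideal execution.

\paragraph{The parameters.} For (a) we may assume that $\epsilon\le1$. Use Lemma~\ref{lem:public} with $k=\lceil\log(1/\delta)\rceil+2g$. Then $152g\eta\le304g\delta/L^2\le\delta$, and the time is $O(g+k^\epsilon)=O(g+\log^\epsilon(1/\delta))$. For (b), use Lemma~\ref{lem:private} with $\eta=\delta/(152g)$. The time is $O(g^2\log(g/\delta))$.

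The last statement of the theorem is Fact~\ref{fact:lower}.
\end{proof}

This proves Results~\ref{res:public} and~\ref{res:private}. For Result~\ref{res:compare}, note that the points of a node $X$ of level $j$ begin at position $X\sigma^{D-j}$ of the list of that level, where $X$ is read as an integer. So Lemma~\ref{lem:nav}(b) gives the handle of the specified point. We apply Lemma~\ref{lem:compare} and bound the error as above.

\section{Approximate range counting}\label{sec:count}
We use the estimator of Cohen~\cite{cohen} to reduce approximate counting to emptiness. Reductions of this kind are standard; see~\cite{ah}.

\begin{theorem}
For every constant $\gamma\in(0,1/2)$ there is a public coin scheme with $O(n)$ words and query time $O((\log\log n)^2)$ that, with probability at least $2/3$, returns the number of points in the query rectangle within a factor $1\pm\gamma$.
\end{theorem}
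\begin{proof}
Let $K=\lceil320/\gamma^2\rceil$. Let $\theta_i=(1+\gamma/4)^i/n^2$ for $0\le i\le m$, where $m=O(\log n)$ is least such that $\theta_m\ge\ln(20K)$. We make $K$ independent copies of the following structure.

Give each point an independent exponential weight of mean $1$, and let $P_i$ be the set of points of weight at most $\theta_i$. Store each $P_i$, with its coordinates replaced by ranks, by Theorem~\ref{thm:main}(a) with error $1/\log n$. Two bit sequences of length $n$ for each $i$ translate coordinates to ranks, by Fact~\ref{fact:succinct}(a). The expected value of $\sum_i|P_i|$ is at most $n\sum_i\theta_i=O(n)$. So all the copies fit in $O(n)$ words except with probability $1/20$. If they do not fit, we store nothing and count this as an error.

Suppose that the rectangle contains $N\ge1$ points. In each copy, the least weight $Z$ in the rectangle is exponential with mean $1/N$. By Chebyshev's inequality, the average of the $K$ values of $Z$ is within a factor $1\pm\gamma/4$ of $1/N$, except with probability $1/20$. All $K$ values lie in $(\theta_0,\theta_m]$, except with probability $1/20+K/n$.

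In each copy, a binary search with $O(\log\log n)$ emptiness queries finds the least $\theta_i\ge Z$, which is at most $(1+\gamma/4)Z$. We output the reciprocal of the average of these $K$ thresholds. It lies between $N/(1+\gamma/4)^2$ and $N/(1-\gamma/4)$, and hence is within a factor $1\pm\gamma$ of $N$. If some search finds no point at all, we output $0$. This gives the right answer when $N=0$. The emptiness queries add $o(1)$ to the error, so the total error is at most $3/20+o(1)$.
\end{proof}

\section{Conclusion and open problems}\label{sec:conclusion}
With bounded error and public coins, planar range emptiness is no harder than predecessor searching in a polynomial universe. Both take $\Theta(\log\log n)$ time in linear space. Earlier structures paid extra time or space to recover coordinates. A decision problem only needs to compare them, and the query contains enough information to guide the comparison.

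Three questions remain. The first is whether errors are necessary. A lower bound of $\log^{\Omega(1)}n$ for deterministic schemes in linear space would, by Result~\ref{res:private}, give an exponential separation between deterministic and randomised query schemes for a basic problem. The second is whether private coins suffice for $O(\log\log n)$ time. In our scheme, each of about $\log\log n$ scales gets an equal share of the space for its checksums, and so each needs about $\log\log n$ samples. The third is whether a point can be reported in $\log^{o(1)}n$ time in linear space. Our method does not apply there, because the query proposes no digits to be tested.

\begin{thebibliography}{99}
\small
\bibitem{abr} S.~Alstrup, G.~S.~Brodal and T.~Rauhe. New data structures for orthogonal range searching. In {\em FOCS}, 2000.
\bibitem{ah} B.~Aronov and S.~Har-Peled. On approximating the depth and related problems. {\em SIAM J. Comput.}, 38(3), 2008.
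\bibitem{bf} P.~Beame and F.~Fich. Optimal bounds for the predecessor problem and related problems. {\em J. Comput. Syst. Sci.}, 65(1), 2002.
\bibitem{bbpv} D.~Belazzougui, P.~Boldi, R.~Pagh and S.~Vigna. Monotone minimal perfect hashing: searching a sorted table with $O(1)$ accesses. In {\em SODA}, 2009.
\bibitem{bmrv} H.~Buhrman, P.~B.~Miltersen, J.~Radhakrishnan and S.~Venkatesh. Are bitvectors optimal? {\em SIAM J. Comput.}, 31(6), 2002.
\bibitem{clp} T.~M.~Chan, K.~G.~Larsen and M.~P\u{a}tra\c{s}cu. Orthogonal range searching on the RAM, revisited. In {\em SoCG}, 2011.
\bibitem{cw} T.~M.~Chan and B.~T.~Wilkinson. Adaptive and approximate orthogonal range counting. In {\em SODA}, 2013.
\bibitem{chazelle} B.~Chazelle. A functional approach to data structures and its use in multidimensional searching. {\em SIAM J. Comput.}, 17(3), 1988.
\bibitem{clark} D.~Clark. {\em Compact Pat Trees}. PhD thesis, University of Waterloo, 1996.
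\bibitem{cohen} E.~Cohen. Size-estimation framework with applications to transitive closure and reachability. {\em J. Comput. Syst. Sci.}, 55(3), 1997.
\bibitem{dhkp} M.~Dietzfelbinger, T.~Hagerup, J.~Katajainen and M.~Penttonen. A reliable randomized algorithm for the closest-pair problem. {\em J. Algorithms}, 25(1), 1997.
\bibitem{fg} P.~Ferragina and R.~Grossi. The string B-tree: a new data structure for string search in external memory and its applications. {\em J. ACM}, 46(2), 1999.
\bibitem{fh} J.~Fischer and V.~Heun. Space-efficient preprocessing schemes for range minimum queries on static arrays. {\em SIAM J. Comput.}, 40(2), 2011.
\bibitem{fks} M.~Fredman, J.~Koml\'os and E.~Szemer\'edi. Storing a sparse table with $O(1)$ worst case access time. {\em J. ACM}, 31(3), 1984.
\bibitem{gglp} M.~Goswami, A.~Gr{\o}nlund, K.~G.~Larsen and R.~Pagh. Approximate range emptiness in constant time and optimal space. In {\em SODA}, 2015.
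\bibitem{gl} A.~Gr{\o}nlund and K.~G.~Larsen. Towards tight lower bounds for range reporting on the RAM. In {\em ICALP}, 2016.
\bibitem{ggv} R.~Grossi, A.~Gupta and J.~S.~Vitter. High-order entropy-compressed text indexes. In {\em SODA}, 2003.
\bibitem{gorr} R.~Grossi, A.~Orlandi, R.~Raman and S.~S.~Rao. More haste, less waste: lowering the redundancy in fully indexable dictionaries. In {\em STACS}, 2009.
\bibitem{jacobson} G.~Jacobson. Space-efficient static trees and graphs. In {\em FOCS}, 1989.
\bibitem{kk-lower} D.~Kempa and T.~Kociumaka. Cell-probe lower bounds and complexity-preserving reductions for suffix array queries. arXiv:2608.19172, 2026.
\bibitem{kk-isa} D.~Kempa and T.~Kociumaka. Constant-time inverse suffix array queries in compact space and sublinear-time construction of suffix array indexes. arXiv:2608.19123, 2026.
\bibitem{mnsw} P.~B.~Miltersen, N.~Nisan, S.~Safra and A.~Wigderson. On data structures and asymmetric communication complexity. {\em J. Comput. Syst. Sci.}, 57(1), 1998.
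\bibitem{nair} M.~Nair. On Chebyshev-type inequalities for primes. {\em Amer. Math. Monthly}, 89(2), 1982.
\bibitem{nisan} N.~Nisan. The communication complexity of threshold gates. In {\em Combinatorics, Paul Erd\H{o}s is Eighty}, vol.~1, 1993.
\bibitem{pt06} M.~P\u{a}tra\c{s}cu and M.~Thorup. Time-space trade-offs for predecessor search. In {\em STOC}, 2006.
\bibitem{pt07} M.~P\u{a}tra\c{s}cu and M.~Thorup. Randomization does not help searching predecessors. In {\em SODA}, 2007.
\bibitem{sv} P.~Sen and S.~Venkatesh. Lower bounds for predecessor searching in the cell probe model. {\em J. Comput. Syst. Sci.}, 74(3), 2008. Preprint, 2003.
\bibitem{thankachan} S.~V.~Thankachan. Compressed inverse suffix arrays. arXiv:2607.17287, 2026.
\bibitem{willard} D.~Willard. Log-logarithmic worst-case range queries are possible in space $\Theta(N)$. {\em Inform. Process. Lett.}, 17(2), 1983.
\bibitem{yao} A.~C.-C.~Yao. Should tables be sorted? {\em J. ACM}, 28(3), 1981.
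\end{thebibliography}

\appendix
\section{Proofs of two known facts}

\subsection{Blind search}
We prove Fact~\ref{fact:blind}. Put $B=\lceil\sqrt L\,\rceil$, and suppose first that $k\le B$. We store the numbers $d_1,\ldots,d_{k-1}$, where $d_i$ is the number of leading bits shared by $v_i$ and $v_{i+1}$.

We first select a candidate. Start with the interval of all indices. While it has more than one index, let $d_i$ be the least stored value between consecutive indices of the interval. All numbers in the interval share their first $d_i$ bits. The next bit is $0$ for those up to $v_i$, and $1$ for the rest. Keep the part in which this bit agrees with the corresponding bit of $y$.

The interval always contains a number whose common prefix with $y$ is longest. Indeed, if $y$ shares the first $d_i$ bits, then the part that we keep is strictly better than the other. If it does not, then all the numbers in the interval tie. Let $v_c$ be the number that remains. One oracle call gives its order relative to $y$, and the length $d$ of their common prefix.

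If $v_c=y$, the answer is $c-1$. Otherwise let $[a,a']$ be the interval of indices whose numbers share at least $d+1$ leading bits with $v_c$. It is determined by the stored values. These numbers compare with $y$ as $v_c$ does. No number shares exactly $d$ bits with $v_c$, since it would share more than $d$ bits with $y$. So every number outside the interval shares fewer than $d$ bits with $v_c$, and compares with $y$ as it does with $v_c$. The answer is therefore $a'$ if $v_c<y$, and $a-1$ if $v_c>y$.

The stored values occupy $O(Bg)=o(L)$ bits. The candidate depends only on them and on fewer than $B$ bits of $y$. We extract those bits with a constant number of lookups, in tables indexed by the stored values and by a block of $\lfloor L/2\rfloor$ bits of $y$. Two further lookups give the candidate and the answer. The tables take $n^{1/2+o(1)}$ bits.

For general $k\le L^3\le B^6$, we store the common prefix lengths for each of the subsequences $S_e=(v_1,v_{1+B^e},v_{1+2B^e},\ldots)$, $0\le e\le5$. This takes $O(kg)$ bits. The sequence $S_5$ has at most $B$ members, and we search it as above. If none is smaller than $y$, the answer is $0$. Otherwise, given the last member of $S_e$ that is smaller than $y$, the last such member of $S_{e-1}$ is among the at most $B$ consecutive members starting there. So six searches suffice. \hfill$\rule{6pt}{6pt}$

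\subsection{The lower bound}
We derive Fact~\ref{fact:lower} from Fact~\ref{fact:pt}. Take $n=N^4$ coloured keys from $[N^5]$. The queries whose predecessor is red form at most $n$ disjoint intervals. Divide $[N^5]$ into $N^2$ segments of length $N^3$, and index the segments by pairs $(I,J)\in[N]^2$. Cutting the intervals at the segment boundaries gives at most $n+N^2$ pieces.

For a piece that covers the offsets $[\alpha,\beta]$ of segment $(I,J)$, create the point $(IN^3+\alpha,\,JN^3+\beta)$. A query at offset $c$ of segment $(I,J)$ has a red predecessor if and only if the rectangle
\[
[\,IN^3,\;IN^3+c\,]\times[\,JN^3+c,\;(J+1)N^3-1\,]
\]
contains a point. The points lie in $[n]\times[n]$. Replace their coordinates by ranks, breaking ties arbitrarily. Two arrays of $O(n)$ words translate a rectangle to the new coordinates with $O(1)$ probes. Thus a range emptiness scheme for $O(n)$ points gives a coloured predecessor scheme with the same error, $O(n)$ more words and $O(1)$ more probes. \hfill$\rule{6pt}{6pt}$

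\end{document}
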